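# The largest isosceles sets in almost every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the largest isosceles set in $\mathbb R^d$ has exactly $\binom{d+1}2+1$ points unless $d$ is within a bounded distance of an odd square. In the same dimensions we determine the largest size of a two-distance set to within one. We also prove that Blokhuis' bound $\binom{d+2}2$ for two-distance sets is attained only for $d=1$ and $d=8$.

## 1. Introduction

A finite set is *isosceles* if any three of its points determine at most two distances. Erdős [9] asked for the largest size $\operatorname{iso}(d)$ of such a set in $\mathbb R^d$. Let $g(d)$ and $M(d)$ be the largest sizes of a two-distance set and of a spherical two-distance set in $\mathbb R^d$. We use the following known results.

* **(A)** $g(d)\le\binom{d+2}2$ (Blokhuis [4]; Bannai, Bannai and Stanton [3]).
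* **(B)** If a two-distance set in $\mathbb R^d$ has more than $2d+3$ points, its squared distances have ratio $(\kappa-1):\kappa$ for an integer $\kappa\ge2$ (Larman, Rogers and Seidel [12]).
* **(C)** $M(d)\le d(d+3)/2$ (Delsarte, Goethals and Seidel [8]). If $d\ge7$ and $d+3$ is not an odd square, then $M(d)=\binom{d+1}2$ (Glazyrin and Yu [10]).
* **(D)** $\operatorname{iso}(d)=\max\{g(d),M(d)+1,M(d-1)+3\}$ for $d\ge2$ (Yi [14, Theorem 1.4]).

For the values of $g(d)$ and $\operatorname{iso}(d)$ with $d\le8$, see Lisoněk [13] and Ionin [11]. In particular $g(1)=3$, $g(2)=5$ and $g(8)=45$. For $9\le d\le22$, Bu, Lee, Sheng, Tsai, Yi and Yu [5] determined $g(d)$, and Yi [14] determined $\operatorname{iso}(d)$. Yi also proved $278\le\operatorname{iso}(23)\le299$.

For $d\ge24$ the best bounds were, to our knowledge,
$$\tbinom{d+1}2\le g(d)\le\tbinom{d+2}2,\qquad \tbinom{d+1}2+1\le\operatorname{iso}(d)\le\tbinom{d+2}2 .$$
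The lower bounds come from the edge midpoints of a regular simplex, without and with their centroid.

**Theorem 1.** *There is an absolute constant $C_0$ with the following property. If $d\notin[j^2-3,\,j^2+C_0]$ for every odd $j\ge1$, then*
$$\operatorname{iso}(d)=\binom{d+1}2+1\qquad\text{and}\qquad\binom{d+1}2\le g(d)\le\binom{d+1}2+1 .$$

This answers Erdős' question in all but $O(\sqrt x)$ of the dimensions $d\le x$. Some exceptions are necessary, since the formula fails for $d=6,7,8,22,23$. We have not computed $C_0$, and we do not decide between the two possible values of $g(d)$.

The second theorem holds in every dimension.

**Theorem 2.** *$g(d)=\binom{d+2}2$ if and only if $d\in\{1,8\}$.*

This solves Problem 11.1 of [14]. Further examples had been excluded for $d\le23$ in [14], and within one family of coherent configurations in [2].

Indefinite forms were used for few-distance sets by Blokhuis [4], and the matrix $K$ below is used in [5, 6]. Section 4 adapts Balla's matrix projection method [1] to Lorentzian signature; compare also [14, Lemma 8.1]. The algebra in Section 3 is constructed as in the theory of flat moment matrices [7].

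**Notation.** We write $|\cdot|$ for Euclidean and Frobenius norms, $\|\cdot\|$ for the operator norm and $\|\cdot\|_1$ for the trace norm. For a symmetric matrix $A$, put $A(a,b)=a^\top Ab$ and $A(a)=A(a,a)$. Put $a\odot b=\frac12(ab^\top+ba^\top)$. The all-ones matrix is $J$.

## 2. A Lorentzian model

Call a two-distance set $X\subset\mathbb R^d$ *admissible* if it has $N>2d+3$ points and lies in no hyperplane and on no sphere. By (B) we may scale it so that its squared distances are $\gamma-1$ and $\gamma+1$, with $\gamma\ge3$ odd. Put
$$L=\gamma^2-1,\qquad m=d+1,\qquad K_{xy}=\gamma-|x-y|^2 .$$
Then
$$K_{xy}^2=1+L\delta_{xy}.\tag{1}$$

Let $V$ be the orthogonal sum of $\mathbb R^d$ and a plane spanned by null vectors $e,e'$ with $(e,e')=1$. The vectors
$$v_x=\sqrt2\,x+e'+(\gamma/2-|x|^2)\,e$$
satisfy $(v_x,v_y)=K_{xy}$ and $(e,v_x)=1$. They span $V$ because $X$ is admissible.

Thus $K$ has $m$ positive eigenvalues and one negative eigenvalue $-\mu$. Its spectral decomposition gives $p_x\in\mathbb R^m$ and $s_x\in\mathbb R$ with
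$$K_{xy}=\langle p_x,p_y\rangle-s_xs_y,\qquad\sum s_xp_x=0,\qquad\sum s_x^2=\mu .$$
In particular $|p_x|^2=\gamma+s_x^2$. Writing the null vector $e$ in these coordinates gives a unit vector $z\in\mathbb R^m$ such that
$$s_x-\langle z,p_x\rangle\ \text{ is independent of }x.\tag{2}$$

Put
$$S=\sum p_xp_x^\top,\qquad\lambda=\frac{\operatorname{tr}S}m=\frac{N\gamma+\mu}m,\qquad E=S-\lambda I,\qquad\sigma=\frac\mu N .$$
Summing (1) over $y$, and then over $x$, gives
$$S(p_x)+\mu s_x^2=N+L,\tag{3}$$
$$\mu^2+|E|^2+m\lambda^2=N(N+L).\tag{4}$$
From (4) we get the relative bound $\gamma^2(N-m)\le m(N-1)$ of [5]. It implies
$$\gamma^2\le d+3\tag{5}$$
if $N=\binom{d+2}2$, and also if $d\ge5$ and $N\ge\binom{d+1}2+2$.

## 3. Proof of Theorem 2

Let $d\ge3$ and $N=\binom{d+2}2$. We must show that $d=8$. By (A) and (C), $X$ is admissible. Put $n=d+2=\dim V$ and $k=n+2-\gamma^2$. By (5), $k>0$.

The self-adjoint operators on $V$ form a space $\mathcal S$ of dimension $N+n$. In this section $ab\in\mathcal S$ denotes the operator $u\mapsto\frac12\big((u,a)b+(u,b)a\big)$, and $A(u)=(Au,u)$. Define
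$$\Phi(A)=A+\tfrac12(\operatorname{tr}A)I-L^{-1}\sum_xA(v_x)\,v_x^2 .$$
By (1) the operators $v_x^2$ are linearly independent, and $\Phi(v_x^2)=\frac\gamma2I-L^{-1}\sum_yv_y^2$ does not depend on $x$.

Fix one of the vectors $v_x$ and call it $v$. Call $y\in V$ a *sign vector* if $(y,v_x)=\pm1$ for all $x$. For every sign vector $y$,
$$\Phi(y^2-v^2)=y^2+\tfrac12\big((y,y)-\gamma\big)I,\qquad\Phi(I-\gamma v^2)=\tfrac k2I.\tag{6}$$
Hence $A_0=e^2-v^2+\frac\gamma k(I-\gamma v^2)$ satisfies $\Phi(A_0)=e^2$ and $A_0(e)=-(n+2)/k$. So the map
$$\Psi(A)=\Phi(A)+\frac k{n+2}A(e)\,e^2$$
annihilates the $N$-dimensional space spanned by $A_0$ and the $v_x^2-v^2$. Therefore $\operatorname{rank}\Psi\le n$. The form $\psi(a,b,c,u)=\operatorname{tr}\big(\Psi(ab)\,(cu)\big)$ is symmetric in all four arguments.

*The bilinear form $\psi(e,e,\cdot,\cdot)$ is nondegenerate.* Its value at $(a,b)$ is
$$(e,a)(e,b)-L^{-1}\sum(a,v_x)(b,v_x).$$
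Suppose that $a\neq0$ is in its radical, and put $f_x=(a,v_x)$. Then $\sum f_xv_x=L(e,a)e$, and so $|f|^2=L(e,a)^2$. Since $f\ne0$, we may assume $(e,a)=1$. Then
$$\sum f_x=0,\qquad\sum f_xx=0,\qquad\sum f_x|x|^2=-L.$$
Using (1) and expanding $K_{xy}^2$ gives the contradiction
$$L^2=\sum_{x,y}f_xf_yK_{xy}^2=4\Big|\sum f_xxx^\top\Big|^2+2L^2 .$$

*An algebra structure on $V$.* It follows that $\mathcal S=eV\oplus\ker\Psi$. Define $a*b\in V$ by $ab-e(a*b)\in\ker\Psi$. This product is commutative and has unit $e$. It is associative because
$$\psi(e,e,(a*b)*c,u)=\psi(a,b,c,u)$$
is symmetric.

All the $v_x$ have the same square in this algebra. Decompose $V\otimes\mathbb C$ into local algebras and consider one factor. The images of the $v_x$ span it, so their common square is a unit there. We have $(v_x-v)*(v_x+v)=0$, and one of these two elements is a unit. So $v_x=\pm v$ in the factor, which is therefore one-dimensional.

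Consequently the $n$ characters of the algebra are multiples of functionals $(y_j,\cdot)$, where $y_1,\dots,y_n$ is a basis of $V$ consisting of sign vectors, and $(y_j,e)\ne0$. Since $\psi(a,b,c,u)$ is a linear function of $a*b*c*u$, we obtain
$$\Phi(A)=\sum_{j=0}^nc_jA(y_j)\,y_j^2,\qquad y_0=e,\quad c_0=-\frac k{n+2}.$$
The operators $y_0^2,\dots,y_n^2$ are linearly independent, since the null vector $e$ is not proportional to any $y_j$ with $j\ge1$.

*Determining $\gamma$.* Put $t_j=(y_j,y_j)-\gamma$ and $a_j=2c_jt_j/k$. Thus $t_0=-\gamma$ and $a_0=2\gamma/(n+2)$. The second identity in (6) gives $I=\sum_{j=0}^na_jy_j^2$. The first then gives
$$c_i\big((y_i,y_j)^2-1-t_it_j/k\big)=\delta_{ij}.$$
Hence
$$(y_i,y_j)^2=1+t_it_j/k\qquad(0\le i<j\le n).\tag{7}$$
The operator $\sum_{j\ge1}a_jy_j^2=I-a_0e^2$ has inverse $I+a_0e^2$, so
$$a_i\big[(y_i,y_j)+a_0(y_i,e)(y_j,e)\big]=\delta_{ij}\qquad(1\le i,j\le n).\tag{8}$$
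Together these yield
$$1+\frac{t_it_j}k-a_0^2\Big(1-\frac{\gamma t_i}k\Big)\Big(1-\frac{\gamma t_j}k\Big)=0\qquad(1\le i<j\le n).$$

The left side is a bilinear form in $(1,t_i)$ and $(1,t_j)$. If it were nondegenerate, then $t_1=\dots=t_n$, because $n\ge3$. By (7) and (8), the nonzero numbers $(y_j,e)^2$ and $a_j$ would then be independent of $j\ge1$. This contradicts $0=(e,e)=\sum_{j\ge1}a_j(y_j,e)^2$.

So the form is degenerate, which means $a_0^2(1+\gamma^2/k)=1$. This is $4\gamma^2=k(n+2)$, that is,
$$\gamma^2=\frac{(d+4)^2}{d+8}=d+\frac{16}{d+8}.$$
Since $\gamma$ is an integer, $d=8$. ∎

## 4. Fourth moments

From now on $X$ is admissible, $d\ge5$ and $N\ge\binom{d+1}2+2$. Then
$$N=d^2/2+O(d),\qquad L=O(d),\qquad\mu=O(N),\qquad\lambda\asymp\gamma d.$$

A vector $a\in\mathbb R^m$ defines the function $a_x=\langle a,p_x\rangle$ on $X$. Expressions such as $sa$ and $ab$ now denote pointwise products of functions, while $|a|$ remains the norm in $\mathbb R^m$. For a symmetric matrix $A$, let $[A]$ be the function $x\mapsto A(p_x)$. For a function $f$, let $f^\circ$ be $f$ minus its mean, and put $\pi(f)=\sum f_xs_xp_x$. Define
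$$T=\sum s_x^2p_xp_x^\top,\qquad\Omega=2(L+2T)^{-1},$$
$$B_a=\sum s_xa_xp_xp_x^\top,\qquad W_{a,b}=\sum a_xb_xp_xp_x^\top .$$
The trilinear form $B_a(b,c)$ is symmetric, and $\pi(ab)=B_ab$.

Let $\mathcal F$ be the space of functions of mean zero, and define
$$Y:\mathcal F\to\operatorname{Sym}_m\oplus\mathbb R,\qquad Yf=\sum f_x\,(p_xp_x^\top,s_x^2).$$
We identify a matrix $A$ with $(A,0)$. By (1),
$$\langle Yf,Yh\rangle=L\langle f,h\rangle+2\langle\pi(f),\pi(h)\rangle.\tag{9}$$
So $\Gamma=Y^*Y$ maps $sa$ to $s\cdot\big((L+2T)a\big)$, and acts as $L$ on the orthogonal complement of the functions $sa$. For arbitrary functions put
$$\langle f,h\rangle_*=\langle f^\circ,\Gamma^{-1}h^\circ\rangle=L^{-1}\big(\langle f^\circ,h^\circ\rangle-\Omega(\pi(f),\pi(h))\big),\tag{10}$$
with associated seminorm $|\cdot|_*$. We have
$$|sa|_*^2=\langle a,T(L+2T)^{-1}a\rangle\le\tfrac12|a|^2,\qquad|\langle f,h^\circ\rangle|\le|f|_*\,|Yh^\circ|.$$

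Let $Q$ be the orthogonal projection onto $(Y\mathcal F)^\perp$. Since $Y$ is injective,
$$\operatorname{rank}Q=\tbinom{m+1}2+2-N\le m,\qquad\langle QA,A'\rangle=\langle A,A'\rangle-\langle[A],[A']\rangle_* .\tag{11}$$
In particular $|[A]|_*\le|A|$.

By (3), the function $(\mu+\lambda)s^2+[E]$ is constant. Together with (2) this gives
$$|z^2-2sz|_*=|s^2|_*\le\varepsilon:=\frac{|E|}{\mu+\lambda}.\tag{12}$$
As $[I]-s^2$ is also constant, the range of $Q$ contains
$$\iota=(I,-1)/\sqrt m\qquad\text{and}\qquad\varphi=\big(E/(\mu+\lambda),\,1\big).$$

Applying (9) to $sa$ and $sb$ gives
$$\langle B_a,B_b\rangle+\langle s^2,sa\rangle\langle s^2,sb\rangle=\langle a,T(L+2T)b\rangle.\tag{13}$$
Hence $|B_{\Omega a}|\le\sqrt2|a|$. Since $B_a\Omega b=B_{\Omega b}a$, also $\|\Omega B_a\|\le\sqrt2|a|$.

Let $C_i$ be the matrix parts of an orthonormal basis of the range of $Q$. We can evaluate $\sum_xa_xb_xc_xu_x$ by (10) and (11), either as $\langle ac,bu\rangle$ or as $\langle ab,cu\rangle$. This gives two formulas:
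$$W_{a,b}=\tfrac L2\big(\langle a,b\rangle I+ba^\top\big)-L\sum_iC_ia(C_ib)^\top+\tfrac1NSa(Sb)^\top+B_a\Omega B_b,\tag{14}$$
$$W_{a,b}=L\,a\odot b-L\sum_iC_i(a,b)C_i+\tfrac1NS(a,b)S+B_{\Omega B_ab}.\tag{15}$$
Taking the trace of (14) gives
$$\gamma S+T=\tfrac L2(m+1)I-LD+\tfrac1NS^2+H,\tag{16}$$
where $D=\sum C_i^2$ and $H(a,b)=\operatorname{tr}(B_a\Omega B_b)$.

**Lemma 3.** *We have $\|E\|_1=O(\mu+N/\gamma)$. For unit vectors $u$, we have $H(u)^2=O\big(T(u)(\gamma\mu+N)\big)$.*

*Proof.* By (3), $s_x^2\le(N+L)/\mu$. So $\sum s_x^4=O(N)$ and $\operatorname{tr}T=O(\gamma\mu+N)$. Summing (13) with weights $\Omega$ in an eigenbasis of $T$ gives $\operatorname{tr}H\le2\operatorname{tr}T$. Also $\operatorname{tr}D\le m$ and $\operatorname{tr}S^2=O(N^2)$.

Thus $T$, $LD$, $S^2/N$ and $H$ are positive semidefinite with traces $O(\gamma\mu+N)$. The first claim follows from (16).

Write the symmetric part of $\Omega B_u$ as $A+\alpha I$ with $\operatorname{tr}A=0$. Then $\|A\|$ and $\alpha$ are $O(1)$. Since $su$ has mean zero,
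$$H(u)=\langle su,[A]+\alpha s^2\rangle,\qquad|su|^2=T(u).$$
It therefore suffices to show that $|[A]|^2=O(\gamma\mu+N)$.

Diagonalise $A=\sum\alpha_ie_ie_i^\top$. Then
$$|[A]|^2=\sum_i\alpha_i\big\langle A,\,W_{e_i,e_i}-\tfrac L2I\big\rangle .$$
By (14) and the trace bounds above, $\sum_i\|W_{e_i,e_i}-\frac L2I\|_1=O(\gamma\mu+N)$. ∎

## 5. The structure of a sequence of counterexamples

**Proposition 4.** *There is no sequence of admissible sets with $N\ge\binom{d+1}2+2$ and $d-\gamma^2\to\infty$.*

*Proof of Theorem 1 from Proposition 4.* Suppose that the upper bound for $g$ fails for every $C_0=\nu\in\mathbb N$, and choose a counterexample for each $\nu$. Taking $j=1$ shows that $d>\nu$. For large $\nu$ the sets are admissible, by (A) and (C). Since $\gamma$ is odd, (5) and the hypothesis on $d$ force $d-\gamma^2>\nu$. This contradicts Proposition 4. The value of $\operatorname{iso}(d)$ now follows from (C) and (D). ∎

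The plan for Proposition 4 is as follows. Relation (2) yields a direction $w$ in which the points $p_x$ have very small spread. The vectors $\iota$, $\varphi$ and $Q(w\odot u)$ then span more than $m$ dimensions, contrary to (11), except in one borderline situation. Sections 6 and 7 exclude that situation.

Suppose that such a sequence exists. After passing to a subsequence, $\gamma$ is constant or tends to infinity, and one of the following holds.

* **Case I:** $d=O(\gamma^2)$.
* **Case II:** $d/\gamma^2\to\infty$.

Asymptotic notation refers to this sequence and is uniform over the unit vectors and points involved. For matrices it refers to the Frobenius norm unless stated otherwise. Put
$$\tau=\mu/\lambda,\qquad\text{so that}\qquad\tau\asymp\sigma d/\gamma\asymp\sigma\lambda/L .$$

**Lemma 5.** *We have $\tau\to\infty$, $\varepsilon\to0$ and $\|S\|=o(\mu)$. In Case I, $\|S\|=O(\lambda)$ and $\varepsilon^2=O(1/\tau)$. In Case II, $\sigma\to1$.*

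*Proof.* **Suppose first that $\gamma\to\infty$.** Put $\ell=d-\gamma^2$. By (4),
$$\mu^2+|E|^2+\frac{2N\gamma\mu+\mu^2}m=\frac{N^2(\ell+1)}m+NL\asymp\ell d^3 .$$
By Lemma 3 and $\lambda=O(N/\gamma)$, the left side is $O(\mu^2+N^2/\gamma^2)$. Moreover $N^2/\gamma^2=o(\ell d^3)$, because $d/(\ell\gamma^2)=1/\ell+1/\gamma^2\to0$. Hence $N/\gamma=o(\mu)$ and $\tau\to\infty$.

Since $T\preceq\frac{N+L}\mu S$, Lemma 3 and (16) give
$$\gamma\|S\|=O\big(N+\sqrt{\gamma N\|S\|}\big).$$
Thus $\|S\|=O(N/\gamma)$, and
$$|E|^2\le\|E\|\,\|E\|_1=O(\mu N/\gamma)=o(\mu^2).$$
In Case I we have $N/\gamma\asymp\lambda$, which gives the two additional claims. In Case II we have $m\lambda^2=o(N^2)$, so (4) gives $\sigma\to1$.

**Now let $\gamma$ be constant.** We claim that the mean entry of $K$ tends to $-1$. This gives $\mu\ge(1-o(1))N$. Then (4) gives $\sigma\to1$ and $|S|=o(N)$, which proves the lemma.

Translate a set so that its centroid is the origin. Put $q_x=\sqrt2x$, and call the mean of $|q_x|^2$ the *variance* of the set. It equals $\gamma$ minus the mean entry of $K$.

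Consider all sequences of sets with squared distances in $\{\gamma-1,\gamma+1\}$ and $N/d\to\infty$. By a diagonal argument, one of them has the least possible limiting variance. It suffices to show that this limit is $\gamma+1$.

Along this minimising sequence, the covariance matrix of the $q_x$ tends to zero in operator norm. Otherwise, along a subsequence, some bounded coordinate has variance bounded away from zero. Splitting by its sign gives two parts of positive proportion. One of them has variance smaller by a positive constant, contradicting minimality.

Since the covariance matrix has bounded trace, the mean of $\langle q_x,q_y\rangle^2$ tends to zero. Put $\eta_x=(|q_x|^2-\gamma)/2$, so that
$$K_{xy}=\langle q_x,q_y\rangle-\eta_x-\eta_y .$$
For a subsequential limit distribution of $\eta$, the sum of two independent samples lies in $\{\pm1\}$ almost surely. So that distribution is a point mass at $\frac12$ or at $-\frac12$.

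For $f$ of mean zero, (1) gives
$$0\le\sum_{x,y}f_xf_y\langle q_x,q_y\rangle^2=L|f|^2+4\Big\langle\sum f_x\eta_xq_x,\sum f_xq_x\Big\rangle-2\langle f,\eta\rangle^2 .$$
Summing over an orthonormal basis of the linear functions of $q_x$ yields
$$\sum\eta_x|q_x|^2\ge-Ld/4=-o(N).$$
This excludes $-\frac12$, so the limiting variance is $\gamma+1$. ∎

**Lemma 6.** *The second smallest eigenvalue of $T$ is at least a positive constant times $\sigma\lambda$. In Case I, $\|T\|=O(\sigma\lambda)$ and $|T-\sigma S|=O(\varepsilon\sigma\lambda)$. In Case II, for each fixed $\delta\in(0,1)$ the set $X_\delta=\{x:s_x^2<1-\delta\}$ has $o(L)$ points.*

*Proof.* Let $\Pi$ be an orthogonal projection of rank two. Then $2|C_i\Pi|^2\le|C_i|^2+|\Pi C_i\Pi|^2$, and $\sum_i|\Pi C_i\Pi|^2\le3$ by Bessel's inequality. So $\operatorname{tr}(\Pi D)\le(m+3)/2$, and (16) gives
$$\operatorname{tr}\big(\Pi(\gamma S+T)\big)\ge L(m-1)/2.$$
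Hence the second smallest eigenvalue of $\gamma S+T$ is at least a positive constant times $\gamma\lambda$.

*Case I.* The matrix part of $Y(s^2)^\circ$ is $T-\sigma S$. By (12),
$$|T-\sigma S|\le\varepsilon\|\Gamma\|\le\varepsilon(L+2\|T\|).$$
So $\|T\|=O(\sigma\lambda)=o(\gamma\lambda)$, and the claims follow.

*Case II.* Here $\gamma\lambda=o(N)$, so (3) gives $E(p_x)\ge\delta N/2$ on $X_\delta$ eventually. Put $S_\delta=\sum_{x\in X_\delta}p_xp_x^\top$. Summing over $X_\delta$ and using $|E|=o(N)$ gives $|X_\delta|=o(|S_\delta|)$. On the other hand,
$$|S_\delta|^2=\sum_{x,y\in X_\delta}(K_{xy}+s_xs_y)^2\le(\gamma+1)^2|X_\delta|+4|X_\delta|^2 .$$
So $|S_\delta|$ and $|X_\delta|$ are both $o(L)$. The eigenvalue claim follows from $\frac12(S-S_{1/2})\preceq T\preceq2S$. ∎

Let $w$ be a unit eigenvector for the least eigenvalue of $T$, and write this eigenvalue as $\theta L/2$. By Lemma 6, on $w^\perp$ we have, in operator norm,
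$$\Omega=O\big(1/(\tau L)\big),\qquad T(L+2T)^{-1}=\tfrac12I+o(1).$$

**Lemma 7.** *We have $\theta=O(1)$ and $|B_w|=O(L)$. For a suitable sign of $w$, we have $|w^2-2sw|_*\to0$.*

*Proof.* By (12), $|2sz|_*\le1+o(1)$. If $\theta\to\infty$ along a subsequence, then $|2sz|_*^2\to2$ along it, which is impossible. So $\theta=O(1)$, and $|B_w|=O(L)$ by (13).

Let $y$ be the component of $z$ in $w^\perp$. Then $\langle2sz,sy\rangle_*=|y|^2+o(1)$. Since $B_{\Omega y}w=B_w\Omega y=o(1)$,
$$\langle z^2,sy\rangle_*=\tfrac12B_{\Omega y}(z)=\tfrac12B_{\Omega y}(y)+o(1)\le|y|^3/\sqrt2+o(1).$$
By (12) these two inner products differ by $o(1)$. As $|y|\le1$, it follows that $y\to0$. So we may assume $|z-w|\to0$, and (12) gives the claim. ∎

Let $G$ be the matrix part of $L^{-1}Y(w^2)^\circ$, and let $Z$ be its compression to $w^\perp$. Let $\xi$ be the component of $B_ww/L$ in $w^\perp$. By Lemma 7, $\xi=O(1)$.

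**Lemma 8.**

1. $G=2B_w/L+O(|\xi|)+o(1)$ *and* $Gw=2\theta w+2\xi+o(1)$.
2. $|Z|^2+6|\xi|^2\le2\theta(1-\theta)+o(1)$.
3. $\sigma S(w)=\theta L/2+o(L)$, $\ \|W_{w,w}-LG\|=o(L)$ *and* $|w^2-2sw|^2=o(L)$.

*Proof.* Write $h=(w^2-2sw)^\circ$ as $sa+h_0$, where $a\perp w$ and $h_0$ is orthogonal to all $su$ with $u\perp w$. These two subspaces of $\mathcal F$ are $\Gamma$-invariant, and $\Gamma\preceq(1+\theta)L$ on the second. By Lemma 7, $|h_0|^2=o(L)$ and $|Yh_0|=o(L)$.

Pairing $h$ with $su$ for $u\perp w$ gives $Ta=L\xi$. Hence
$$a=o(1),\qquad|h|^2=o(L),\qquad|Y(sa)|^2=\big(2|\xi|^2+o(1)\big)L^2.$$
We have $Y(w^2)^\circ=2Y(sw)+Y(sa)+o(L)$. Also $B_aw=B_wa=o(L)$, and
$$B_w(w)=2T(w)+\langle h,sw\rangle=\theta L+o(L).$$
This proves part 1.

The vectors $Y(sw)$ and $Y(sa)$ are orthogonal by (13). Using part 1,
$$|Z|^2+4\theta^2+8|\xi|^2+o(1)=|G|^2\le L^{-2}|Y(w^2)^\circ|^2=2\theta(1+\theta)+2|\xi|^2+o(1).$$
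This is part 2.

Finally, $T(w)-\sigma S(w)=\langle s^2,(w^2)^\circ\rangle=o(L)$ by (12). Therefore
$$S(w)\|S\|/N=O(L\|S\|/\mu)=o(L).$$
This quantity bounds the operator norm of $W_{w,w}-LG=S(w)S/N$. It also bounds $|w^2-2sw|^2-|h|^2=S(w)^2/N$. ∎

**Lemma 9.** *Along a subsequence, $\theta\to\frac12$, $\xi\to0$ and $Z=\frac12\Pi_U+o(1)$, where $\Pi_U$ is the projection onto a plane $U\subset w^\perp$. Moreover, every unit vector in the range of $Q$ has the form*
$$c_1\iota+c_2\varphi+Q(w\odot u)\qquad\text{with }u\perp U\text{ and }c_1,c_2,u=O(1).\tag{17}$$

*Proof.* The unit vectors of the $m$-dimensional space $w\odot\mathbb R^m$ are
$$A=\alpha\,w\odot w+\sqrt2\,w\odot u,\qquad u\perp w,\quad\alpha^2+|u|^2=1.$$
By (10) and Lemma 8,
$$|sw|_*^2=\frac\theta{2(1+\theta)},\qquad\langle sw,wu\rangle_*=\frac{\langle\xi,u\rangle}{1+\theta},\qquad|wu|_*^2\le Z(u)-\frac{2\langle\xi,u\rangle^2}{1+\theta}+o(1).\tag{18}$$
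With (11) and Lemma 7, this gives $|QA|^2\ge q(\alpha,u)-o(1)$, where
$$q(\alpha,u)=\frac{(1-\theta)\alpha^2-4\sqrt2\,\alpha\langle\xi,u\rangle+4\langle\xi,u\rangle^2}{1+\theta}+|u|^2-2Z(u).$$

Up to errors $o(1)$, the vectors $\iota,\varphi$ are orthonormal and orthogonal to every such $A$. Their orthogonal complement in the range of $Q$ has dimension at most $m-2$. So there is a two-dimensional space of pairs $(\alpha,u)$ on whose unit vectors $QA=o(1)$, and hence $q\le o(1)$.

Choose a plane $U\subset w^\perp$ containing all the vectors $u$ that occur in this space, and identify $U$ isometrically with $\mathbb R^2$. Pass to a subsequence along which this space, $\theta$, $|\xi|$, $|Z|$, $\Pi_U\xi$ and the compression of $Z$ to $U$ all converge. The next two paragraphs concern the limits.

The space contains a unit vector $(0,u_1)$, so $Z(u_1)\ge\frac12$. By Lemma 8(2), $0<\theta<1$. The space also contains a nonzero vector $(\alpha,u_2)$ with $u_2\perp u_1$. Since $\theta<1$ we have $u_2\ne0$, and we scale so that $|u_2|=1$. Minimising $q$ over $\alpha$ gives
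$$Z(u_2)\ge\frac12-\frac{2|\xi|^2}{1-\theta}.$$

Put $t=\min\{\frac12,\,2|\xi|^2/(1-\theta)\}$. By Lemma 8(2),
$$0\ge\tfrac14+\big(\tfrac12-t\big)^2+3t(1-\theta)-2\theta(1-\theta)=\tfrac t2-\tfrac{t^2}8+2\big(\tfrac12-\theta+\tfrac{3t}4\big)^2 .$$
Hence $t=0$ and $\theta=\frac12$. Thus $\xi=0$, $Z(u_1),Z(u_2)\ge\frac12$ and $|Z|^2\le\frac12$. This proves the first assertion.

It follows that $q(\alpha,u)=\alpha^2/3+|u-\Pi_Uu|^2+o(1)$. So $Q$ is uniformly bounded below on the $(m-2)$-dimensional space $w\odot U^\perp$. The image of this space is asymptotically orthogonal to $\iota$ and $\varphi$. Since $\operatorname{rank}Q\le m$, (17) follows. ∎

## 6. Case II is impossible

By Lemmas 5, 8 and 9, $\sum w_x^2=L/4+o(L)$, and $h=w(w-2s)$ satisfies $|h|^2=o(L)$.

Let $\delta\to0$ so slowly that $|X_\delta|=o(L)$ still holds. On $X_\delta$ we have $w_x^2\le2|h_x|+4$, so these points contribute $o(L)$ to $\sum w_x^2$. Outside $X_\delta$ we have $|s_x|=1+o(1)$, by (3).

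Put $X'=\{x\notin X_\delta:w_x/s_x>1\}$ and $r=|X'|$. Outside $X_\delta\cup X'$ we have $|h_x|\ge|s_x||w_x|$, and on $X'$ we have $|h_x|\ge|s_x||w_x-2s_x|$. Therefore
$$\sum_{x\notin X'}w_x^2=o(L),\qquad\sum_{x\in X'}(w_x-2s_x)^2=o(L),\qquad r=\frac L{16}+o(L).$$

Let $\chi_x$ be the sign of $s_x$, and let $u$ be the component of $\sum_{X'}\chi_xp_x$ in $w^\perp$. We have $\sum_{X'}\chi_xs_x=r+o(L)$ and $\sum_{X'}\chi_xw_x=2r+o(L)$. Hence
$$(3+o(1))r^2+|u|^2=\sum_{x,y\in X'}\chi_x\chi_yK_{xy}\le r^2+(\gamma-1)r.\tag{19}$$
So $\gamma\le7$ eventually. Since $r$ is an integer, $\gamma=7$ and $r=3$.

Now (19) forces $u\to0$ and $K|_{X'}=6I+\chi\chi^\top$. Also $X_\delta$ is empty eventually. For $x\notin X'$ we have $w_x=o(1)$, and so
$$\sum_{y\in X'}\chi_yK_{xy}=-3s_x+o(1).$$
The three summands are $\pm1$, so they are equal.

Consequently every vector supported on $X'$ and orthogonal to $\chi$ lies in the $6$-eigenspace of $K$. The positive eigenvalues of $K$ are those of $S$, so $S$ has the eigenvalue $6$ at least twice. As $T\preceq2S$, this contradicts Lemma 6.

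## 7. Case I is impossible

In this case
$$m\asymp L\asymp\gamma^2,\qquad\lambda^2/N=\big(\tfrac12+o(1)\big)L,\qquad\tau=O(\gamma).$$
We first show that the matrices $B_u$ nearly define an associative product. We then show that this is incompatible with the fourth moments on $U$.

**Step 1: $D$ is bounded on a hyperplane.** By Lemma 6, $|Sw|=O\big(\lambda(\varepsilon+1/\tau)\big)$. Put
$$w^*=w-\frac{2\lambda}{LN}Sw=w+O(\varepsilon+1/\tau).$$
We claim that $D(a)=O(1)$ for unit vectors $a\perp w^*$.

For an orthonormal basis $(e_j)$ we have $D(a)=\sum_j|Q(a\odot e_j)|^2$. By (17),
$$D(a)=O\Big(1+\sum_{i,j}\langle Q(w\odot e_i),a\odot e_j\rangle^2\Big)=O\Big(1+\Big|\sum_lC_lw(C_la)^\top\Big|^2\Big).$$
We evaluate the last matrix by (14). First, $|B_w\Omega B_a|\le\sqrt2|B_w|=O(L)$ and $|Sw||Sa|/N=O(L)$. Next, $W_{w,a}-S(w,a)S/N$ is the matrix part of $Y(wa)^\circ$. By (9) and Lemma 8,
$$|Y(wa)^\circ|^2\le L\,W_{w,w}(a)+2|B_wa|^2=O(L^2).$$
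Thus
$$\sum_lC_lw(C_la)^\top=\tfrac12\langle w^*,a\rangle I-\frac{S(w,a)}{LN}E+O(1).$$
The first term vanishes. Since $|E|\asymp\varepsilon\tau\lambda$, the second is $O(\varepsilon^2\tau+\varepsilon)$, which is $O(1)$ by Lemma 5. This proves the claim.

**Step 2: $T$ is nearly scalar on $w^\perp$.** For a unit vector $a$, Lemma 6 and (13) give
$$H(a)\le\Omega(w)|B_wa|^2+O\big(|B_a|^2/(\sigma\lambda)\big)=O(\sigma\lambda).$$
Put $\lambda_0=L(m+1)/(2\gamma)$, so that $\lambda_0\sim\lambda$. By (16) and Step 1,
$$S(u,v)=\lambda_0\langle u,v\rangle+O(\lambda/\gamma)\qquad\text{for unit }u,v\perp w^*.\tag{20}$$
Since $\|S\|=O(\lambda)$ and $\sqrt m=O(\gamma)$, it follows that $|E|\le|S-\lambda_0I|=O(\lambda)$. Therefore
$$\varepsilon=O(1/\tau),\qquad|w^*-w|=O(1/\tau),\qquad|T-\sigma S|=O(L).$$
Put $\omega=2/(L+2\sigma\lambda_0)\asymp1/(\tau L)$. On $w^\perp$ we obtain, in operator norm,
$$T=\sigma\lambda_0I+O(L),\qquad\Omega=\omega\big(I+O(1/\tau)\big).\tag{21}$$

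Put $\beta_u=\omega B_u$. Then $|\beta_u|=O(|u|)$ and $|\beta_w|=O(1/\tau)$. By (13), (21) and the bound $|\langle s^2,su\rangle|\le\varepsilon|Y(su)|$,
$$\langle\beta_u,\beta_v\rangle=2\langle u,v\rangle+O(|u||v|/\tau)\qquad\text{for }u,v\perp w.\tag{22}$$

**Step 3: approximate associativity.** Let $u,v\perp w^*$ be unit vectors. By Step 1, $\sum_i|C_iu||C_iv|=O(1)$. Comparing (14) and (15), and using $|E|=O(\lambda)$, gives
$$B_u\Omega B_v-B_{\Omega B_uv}=\Big(\frac{\lambda S(u,v)}N-\frac L2\langle u,v\rangle\Big)I+O(L).$$
We have
$$\frac{\lambda\lambda_0}N=\frac L2\cdot\frac{\gamma+\sigma}\gamma\cdot\frac{m+1}m=\frac L2+O(L/\gamma).$$
So the coefficient of $I$ is $O(L/\gamma)$ by (20), and the whole right side is $O(L)$.

Let $u*v$ be the component of $\beta_uv$ in $w^\perp$. Multiply the last estimate by $\omega$. Using (21), $\Omega(w)/\omega=O(\tau)$ and $|\beta_w|=O(1/\tau)$, we get
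$$\beta_{u*v}=\beta_u\beta_v+O(1/\tau).\tag{23}$$

Choose orthonormal $a,b\perp w^*$ at distance $o(1)$ from $U$. Put
$$\Delta=\langle a*a,b*b\rangle-|a*b|^2,\qquad\rho=\max\{|a*a|,|b*b|,|a*b|\}=O(1).$$
Symmetric matrices satisfy $\langle\beta_a^2,\beta_b^2\rangle=|\beta_a\beta_b|^2$. So (22) and (23) give
$$\Delta=O(\rho/\tau+1/\tau^2).$$

We show that $\rho\to0$. By Lemmas 8 and 9,
$$4B_w/L=\Pi_U+2ww^\top+o(1).\tag{24}$$
For unit $c\perp w$, (12) and (13) give $\langle\beta_c,B_w\rangle=o(L)$. Also $\beta_c(w)=o(1)$. Hence
$$\langle c,\,a*a+b*b\rangle=\langle\beta_c,\Pi_U\rangle+o(1)=o(1),$$
so $a*a+b*b\to0$. Since
$$|a*a+b*b|^2=|a*a|^2+|b*b|^2+2|a*b|^2+2\Delta,$$
we conclude that $\rho\to0$, and therefore $\Delta=o(1/\tau)$.

**Step 4: the contradiction.** We compute
$$\Lambda=\Omega(B_aa,B_bb)-\Omega(B_ab,B_ab)$$
in two ways.

First, by (21), the components in $w^\perp$ contribute $\omega^{-1}\big(\Delta+O(\rho^2/\tau)\big)=o(L)$. By (24), the components along $w$ contribute
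$$\frac2{(1+\theta)L}\big(B_w(a)B_w(b)-B_w(a,b)^2\big)=\frac L{12}+o(L).$$
So $\Lambda=L/12+o(L)$.

Second, evaluate $\langle a^2,b^2\rangle=\langle ab,ab\rangle$ by (10) and (11). By (20), $S(a)S(b)/N=L/2+o(L)$ and $S(a,b)^2/N=o(L)$. This gives
$$\Lambda/L=\langle Q(a\odot a),Q(b\odot b)\rangle-|Q(a\odot b)|^2+o(1).\tag{25}$$

Let $A$ be one of $a\odot a$, $b\odot b$, $a\odot b$. By (11), Lemma 7, (18) and (24),
$$\langle QA,w\odot w\rangle=-\frac{2\langle A,B_w\rangle}{(1+\theta)L}+o(1)=-\tfrac13\operatorname{tr}A+o(1),\qquad|Q(w\odot w)|^2=\tfrac13+o(1).$$
So the vector $R=Q\big(A+(\operatorname{tr}A)\,w\odot w\big)$ is asymptotically orthogonal to $Q(w\odot w)$. It is also asymptotically orthogonal to $\iota$ and $\varphi$.

For unit $u$ orthogonal to both $w$ and $U$, (18) and Lemma 9 give $|wu|_*=o(1)$. Hence $\langle R,Q(w\odot u)\rangle=o(1)$ by (11). By (17), $R=o(1)$.

Thus $Q(a\odot a)$ and $Q(b\odot b)$ both equal $-Q(w\odot w)+o(1)$, while $Q(a\odot b)=o(1)$. Now (25) gives $\Lambda=L/3+o(L)$, contradicting the first computation.

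This proves Proposition 4, and with it Theorem 1. ∎
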